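\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Prym}{\operatorname{Prym}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\title{Random Heegaard splittings and $\SU(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

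\begin{document}

\begin{abstract}
Fix $g\geq 3$, and reglue the genus-$g$ Heegaard splitting of $S^3$ by a random word of length $n$ in the Torelli group. We prove that, outside an event of exponentially small probability, the resulting homology sphere has exponentially many conjugacy classes of nondegenerate $\SU(2)$ representations with dense image. The same holds for random $\Z/2\Z$-homology spheres in every genus $g\geq 2$, and for random walks on terms of the lower central series of the Torelli group on which the Casson invariant vanishes identically.
\end{abstract}

\maketitle

\section{Introduction}

Problem 3.105(A) on Kirby's list \cite{kirby} asks whether every integer homology 3-sphere $Y\not\cong S^3$ admits an irreducible representation $\pi_1(Y)\to\SU(2)$. The Casson invariant gives a positive answer whenever it is nonzero. Floer theory does so for surgeries on knots \cite{km}, branched double covers \cite{zentner}, many Stein fillable manifolds \cite{bs-stein}, and toroidal manifolds \cite{lpz,bs-splicing}. Baldwin and Sivek \cite{bs-genus} settled the case of Heegaard genus 2, using the hyperelliptic involution to trade $Y$ for a 3-bridge knot. A typical splitting of higher genus has no such symmetry.

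In this article we treat every genus, and show that almost all homology spheres have a very large number of representations. We interpret ``almost all'' as Dunfield and Thurston \cite{dt} do. Let $S^3=H_-\cup_\Sigma H_+$ be the standard splitting of genus $g$, and let $\Mod$ be the mapping class group of $\Sigma$. For $f\in\Mod$, let $Y_f$ be the manifold obtained by gluing $x\in\partial H_-$ to $f(x)\in\partial H_+$. The integer homology spheres of Heegaard genus at most $g$ are exactly the $Y_f$ with $f$ in the Torelli group $\cI$ \cite{morita1}.

By a \emph{random walk} on a subgroup $\Gamma\leq\Mod$ we mean a sequence $f_n=\phi_n\cdots\phi_1$ in which the $\phi_t$ are independent and share a distribution whose support is finite and generates $\Gamma$ as a semigroup. The group $\cI$ is finitely generated for $g\geq3$ \cite{johnson}. A representation $\rho\colon\pi_1(Y)\to\SU(2)$ is \emph{nondegenerate} if $H^1(Y;\su(2)_\rho)=0$, and we write $\cN(Y)$ for the number of conjugacy classes of nondegenerate representations with dense image. Our main result is the following.

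\begin{theorem}\label{thm:torelli}
Let $g\geq3$, and let $(f_n)$ be a random walk on $\cI$. There is a constant $c>0$ such that
\begin{equation}\label{eq:main}
\Prob\big(\cN(Y_{f_n})\geq e^{cn}\big)\geq 1-e^{-cn}\qquad\text{for all large }n.
\end{equation}
In particular, almost surely $Y_{f_n}$ admits an irreducible $\SU(2)$ representation for all but finitely many $n$.
\end{theorem}

The closest earlier results we know of come from the Casson invariant $\lambda$, whose behavior under random walks was studied by Lubotzky, Maher, and Wu \cite{lmw}. Morita \cite{morita1,morita2} showed that $\lambda(Y_{ff'})-\lambda(Y_f)-\lambda(Y_{f'})$ is a bilinear function of the images of $f,f'\in\cI$ under the Johnson homomorphism. This limits what $\lambda$ can detect:
\begin{itemize}
\item We always have $\lambda(Y_{f_n})=O(n^2)$, so $\lambda$ accounts for only polynomially many representations.
\item On the Johnson kernel $\lambda$ is a homomorphism. Along a symmetric random walk there, it almost surely vanishes infinitely often.
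\item If $\gamma_1\cI=\cI$ and $\gamma_{k+1}\cI=[\cI,\gamma_k\cI]$, then $\lambda$ is identically zero on $\gamma_3\cI$.
\end{itemize}

Our method is not affected by any of this. Let $\Mod[2]$ be the kernel of the action on $H_1(\Sigma;\Z/2\Z)$, so that $H_1(Y_f;\Z)$ has odd order for $f\in\Mod[2]$. What we actually prove is the following, which contains Theorem~\ref{thm:torelli}.

\begin{theorem}\label{thm:general}
Let $g\geq2$, and let $\Gamma$ be a finitely generated normal subgroup of $\Mod$ with $\gamma_k\cI\leq\Gamma\leq\Mod[2]$ for some $k$. Then every random walk on $\Gamma$ satisfies \eqref{eq:main} for some $c>0$.
\end{theorem}

Church, Ershov, and Putman \cite{cep} proved that $\gamma_k\cI$ is finitely generated when $k\geq3$ and $g\geq2k-1$. This gives a large supply of homology spheres for which the Casson invariant says nothing.

\begin{corollary}\label{cor:casson}
Let $k\geq3$ and $g\geq2k-1$. For any random walk on $\gamma_k\cI$, every $Y_{f_n}$ has Casson invariant zero, and \eqref{eq:main} holds.
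\end{corollary}

The case $\Gamma=\Mod[2]$ is of interest already in genus 2. A manifold with no irreducible $\SU(2)$ representations is called \emph{$\SU(2)$-abelian}. Baldwin and Sivek show that there are no such manifolds of genus 2 with first homology of order $3$ or $5$, and they list examples of larger odd order \cite{bs-genus}. Theorem~\ref{thm:general} says that these examples are exponentially rare. The same is then true of Zentner's \emph{$\SU(2)$-simple} knots \cite{zentner}, whose representations with traceless meridians are all binary dihedral.

\begin{corollary}\label{cor:knots}
Let $K_n$ be obtained by regluing a 3-bridge splitting of the unknot by the $n$th step of a random walk on the pure mapping class group of the six-punctured sphere. There is a $c>0$ such that, for all large $n$, the knot $K_n$ is $\SU(2)$-simple with probability at most $e^{-cn}$.
\end{corollary}

We stress that we do not solve Kirby's problem. The set of words about which we can say nothing is exponentially small, but it is infinite, and our argument cannot show that its members all yield either $S^3$ or a manifold with an irreducible representation.

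The proof uses dynamics rather than gauge theory. The representations of $\pi_1(Y_f)$ are the intersections of two Lagrangians in the character variety of $\Sigma$. Each Lagrangian contains representations onto the quaternion group $Q_8$. A homology sphere has no such representations, but they have finite orbits under $\Gamma$, and near these orbits a random word is non-uniformly hyperbolic. The relevant orbits all lie on one Lagrangian torus. Large Dehn twists wrap any disk transverse to this torus around it many times, which lets us both duplicate the disk and move it from one finite orbit to another. A random word does this a linear number of times.

The twisting mechanism comes from Goldman's work \cite{goldman86,goldman97} and the torus action of Jeffrey and Weitsman \cite{jw}. The way we extract many orbits from non-uniform hyperbolicity is modeled on Katok's horseshoes \cite{katok}, and the estimate in Lemma~\ref{lem:perron} is a version of the Lyapunov--Perron method. Related dynamics on character varieties of punctured tori were studied by Brown \cite{brown} and Chung \cite{chung}.

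\subsection*{Organization}
In Section~\ref{sec:quaternion} we describe the finite orbits and the action of $\Gamma$ on their tangent spaces. In Section~\ref{sec:twists} we construct the mapping classes that duplicate disks. Section~\ref{sec:words} gives a deterministic condition on a word which guarantees many representations. In Section~\ref{sec:random} we show that random words satisfy this condition, and we prove the results above.

\section{From Heegaard splittings to quaternion representations}\label{sec:quaternion}

Throughout the paper $\Gamma$ is as in Theorem~\ref{thm:general}, and $d=3g-3$. Let $X$ be the space of conjugacy classes of irreducible representations $\pi_1(\Sigma)\to\SU(2)$. It is a smooth manifold of dimension $2d$ with $T_\rho X=H^1(\Sigma;\su(2)_\rho)$, and the cup product gives it a symplectic form which is invariant under $\Mod$ \cite{goldman84}. The classes that extend over $H_\pm$ form a Lagrangian submanifold $\cL_\pm\subset X$, with tangent spaces $H^1(H_\pm;\su(2)_\rho)$.

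\begin{lemma}\label{lem:count}
Suppose that $f\in\Mod[2]$, and that $f(\cL_-)\cap\cL_+$ contains $N$ points at which the intersection is transverse. Then $\cN(Y_f)\geq N-3\cdot120^g$.
\end{lemma}

\begin{proof}
By van Kampen's theorem, $f(\cL_-)\cap\cL_+$ is the set of conjugacy classes of irreducible representations of $\pi_1(Y_f)$. The Mayer--Vietoris sequence identifies $H^1(Y_f;\su(2)_\rho)$ with the intersection of the two tangent spaces at $\rho$, so the transverse points are nondegenerate.

If an irreducible $\rho$ does not have dense image, then up to conjugacy its image lies either in the normalizer of a maximal torus or in one of three finite groups of order at most $120$. The first case would give a surjection $\pi_1(Y_f)\to\Z/2\Z$, which does not exist. The second accounts for at most $3\cdot120^g$ classes, since $\pi_1(Y_f)$ has $g$ generators.
\end{proof}

For each nontrivial character $\chi\colon\pi_1(\Sigma)\to\{\pm1\}$, let $V_\chi=H^1(\Sigma;\R_\chi)$. This is the $(-1)$-eigenspace of the deck transformation on the first cohomology of the corresponding double cover, and it is a symplectic vector space of dimension $2g-2$. A mapping class fixing $\chi$ has two lifts to this cover, so we get the Prym representation
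\[ \Prym_\chi\colon \operatorname{Stab}(\chi)\to\Sp(V_\chi)/\{\pm1\}. \]
The following is well known (compare \cite{looijenga}).

\begin{lemma}\label{lem:dense}
The group $\Prym_\chi(\Gamma)$ is Zariski dense for every $\chi$.
\end{lemma}

\begin{proof}
Choose a subsurface $\Sigma'$ of genus $g-1$, with connected boundary, on which $\chi$ is trivial. Then $V_\chi\cong H^1(\Sigma';\R)$ equivariantly for the mapping classes supported in $\Sigma'$, so $\Prym_\chi$ has Zariski dense image. Since $\cI$ is normal in $\operatorname{Stab}(\chi)$, the Zariski closure of $\Prym_\chi(\cI)$ is a normal subgroup of the simple group $\Sp(V_\chi)/\{\pm1\}$.

Now pick a separating curve such that $\chi$ is nontrivial on both sides of it. Its two lifts are nonseparating, with opposite homology classes, and these classes are anti-invariant. The Dehn twist about this curve therefore acts on $V_\chi$ as a nontrivial transvection. Thus $\Prym_\chi(\cI)$ is dense. Every term in the lower central series of a Zariski dense subgroup of a simple group is again dense, so $\Prym_\chi(\gamma_k\cI)$ is dense as well.
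\end{proof}

We next choose a pants decomposition $P=\{p_1,\dots,p_d\}$ of $\Sigma$. For its dual graph we take a cycle of length $2g-2$ with every other edge doubled. The edges of this graph can be labeled by the three nontrivial elements of $Q_8/\{\pm1\}\cong(\Z/2\Z)^2$ so that all three labels appear at each vertex.

Let $a_i,b_i$ be a symplectic basis of $H_1(\Sigma;\Z)$ in which the $a_i$ die in $H_-$ and the $b_i$ die in $H_+$. After moving $P$ by a mapping class, we may assume that its curves span the Lagrangian $\langle a_1+b_1,\dots,a_g+b_g\rangle$. The only relations among the curves of $P$ come from the pairs of pants, so the labels define a homomorphism from this Lagrangian to $Q_8/\{\pm1\}$. It extends uniquely to homomorphisms
\[ \varepsilon_-,\varepsilon_+\colon H_1(\Sigma;\Z)\to Q_8/\{\pm1\} \]
which kill all of the $a_i$ and all of the $b_i$, respectively.

Let $\cO\subset X$ be the set of classes of representations $\pi_1(\Sigma)\to Q_8$ that lift $\varepsilon_-$ or $\varepsilon_+$. These are irreducible because $\varepsilon_\pm$ is onto. The set $\cO$ is finite and invariant under $\Mod[2]$. Since $\pi_1(H_\pm)$ is free, we can fix lifts
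\[ \rho_\pm\in\cO\cap\cL_\pm \]
of $\varepsilon_\pm$. The curves of $P$ are sent to traceless elements by every point of $\cO$, so $\cO$ is contained in
\[ F=\{\rho\in X\mid \operatorname{tr}\rho(p_i)=0\text{ for all }i\}. \]

If $\rho\in\cO$ lifts $\varepsilon_\pm$, then the three coordinate axes of $\su(2)$ are invariant under the adjoint action. They carry characters $\chi_1,\chi_2,\chi_3$ which depend only on $\varepsilon_\pm$. Thus
\begin{equation}\label{eq:split}
T_\rho X\cong V_{\chi_1}\oplus V_{\chi_2}\oplus V_{\chi_3}
\end{equation}
as symplectic vector spaces. This identification is well defined up to a sign on each summand, and the derivative of $f\in\Mod[2]$ acts on the summands by $\Prym_{\chi_a}(f)$.

We fix an inner product on each $V_\chi$ compatible with its symplectic form, and we make the sum \eqref{eq:split} orthogonal. We write $\angle(L,L')$ for the smallest angle between nonzero vectors in subspaces $L$ and $L'$. A Lagrangian subspace of $T_\rho X$ is \emph{split} if it is a direct sum of Lagrangian subspaces of the three summands. The derivatives of elements of $\Mod[2]$ preserve this property, and $T_{\rho_\pm}\cL_\pm=\bigoplus_aH^1(H_\pm;\R_{\chi_a})$ is split.

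\section{Dehn twists and the traceless torus}\label{sec:twists}

Define $\theta_i\colon X\to[0,\pi]$ by $\operatorname{tr}\rho(p_i)=2\cos\theta_i$. We use the following facts, due to Goldman \cite{goldman86,goldman97} and Jeffrey and Weitsman \cite{jw}. Consider the open set where, for each pair of pants, the three angles satisfy the strict triangle inequalities and have sum less than $2\pi$.
\begin{itemize}
\item On this set, $(\theta_1,\dots,\theta_d)$ is a proper submersion onto its image, with Lagrangian fibers.
\item The twist flows along the $p_i$ commute and are $2\pi$-periodic. They make this submersion a principal bundle for a torus $\R^d/\Lambda$.
\item The Dehn twist about $p_i$ is the time-$\theta_i$ map of the $i$th flow.
\end{itemize}
The set $F$ is the fiber over $(\frac\pi2,\dots,\frac\pi2)$, which lies in this range.

Let $\tau\in\Mod$ be the product of the fourth powers of the Dehn twists about $p_1,\dots,p_d$, and set $x_i=4\theta_i-2\pi$. For some $r_0\in(0,1)$, a neighborhood of $F$ then has coordinates $(x,y)\in\{|x|<2r_0\}\times\R^d/\Lambda$ in which
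\[ F=\{x=0\},\qquad \tau(x,y)=(x,y+x). \]
We take $r_0$ small enough that closed balls of radius $r_0$ embed in $\R^d/\Lambda$, and we write $\rho=(0,y_\rho)$ for $\rho\in\cO$.

\begin{lemma}\label{lem:psi}
For each $\rho\in\cO$, the Lagrangian $T_\rho F$ is split. Moreover, there is a $\psi\in\Gamma$ which fixes $\cO$ pointwise, such that $\psi(F)$ is transverse to $F$ at every point of $\cO$.
\end{lemma}

\begin{proof}
The derivative of $\operatorname{tr}\rho(p_i)$ along a cocycle $u$ is $\operatorname{tr}(u(p_i)\rho(p_i))$. This depends only on the component of $u$ along the axis containing $\rho(p_i)$. Hence each $d\theta_i$ vanishes on two of the summands in \eqref{eq:split}, and the common kernel $T_\rho F$ of the $d\theta_i$ is split.

Choose a finite-index subgroup $\Gamma_0\leq\Gamma$ which fixes $\cO$ pointwise, and whose image in $\prod_{\rho\in\cO}\Sp(T_\rho X)$ has connected Zariski closure $G$. By Lemma~\ref{lem:dense}, the group $G$ acts on each summand of each $T_\rho X$ through the full symplectic group. Moving a given summand of $T_\rho F$ to a transverse Lagrangian is therefore a nonempty Zariski open condition on $G$. Since $G$ is irreducible, some element of $\Gamma_0$ satisfies all of these finitely many conditions.
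\end{proof}

\begin{definition}
Let $0<r,\delta\leq r_0$. An \emph{$r$-transversal} is a disk $\{y=\zeta(x),\ |x|\leq r\}$, where $\zeta$ is $C^1$ and $\|D\zeta\|\leq1/r$. A \emph{$\delta$-sheet at $\rho\in\cO$} is a disk $\{x=\xi(y),\ |y-y_\rho|\leq r_0\}$, where $\xi$ is $C^1$ and both $|\xi|$ and $\|D\xi\|$ are at most $\delta$.
\end{definition}

\begin{proposition}\label{prop:duplicate}
For all $r,\delta\in(0,r_0]$ there is an $h\in\Gamma$, fixing $\cO$ pointwise, with the following properties for every $\rho\in\cO$.
\begin{enumerate}[label=(\alph*)]
\item If $D$ is any $r$-transversal, then $h(D)$ contains two disjoint $\delta$-sheets at $\rho$.
\item If $L\subset T_\rho X$ has the form $\{y=Ex\}$ with $\|E\|\leq1/r$, then $Dh(L)$ has the form $\{x=E'y\}$ with $\|E'\|\leq\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that (a) and (b) hold for $\tau^{\pm N}$ once $N$ is large. Let $D$ be the graph of $\zeta$, which we lift to a map into $\R^d$. Then $\tau^{\pm N}(D)$ is the graph of $x\mapsto\zeta(x)\pm Nx$.

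If $N\geq2/r$ and $|y-\zeta(0)|\leq Nr/2$, then $x\mapsto\pm(y-\zeta(x))/N$ is a contraction of the ball $|x|\leq r$. So the equation $y=\zeta(x)\pm Nx$ has a unique solution $x=\xi(y)$, and
\[ |\xi(y)|\leq\tfrac2N|y-\zeta(0)|,\qquad \|D\xi\|\leq\tfrac2N. \]
Choose two lifts of $y_\rho$ to $\R^d$ whose distance from $\zeta(0)$ is bounded in terms of $\Lambda$ alone. For large $N$, the graphs of $\xi$ over the balls of radius $r_0$ about these lifts are $\delta$-sheets at $\rho$. They are disjoint, because they are the images of disjoint subsets of $D$. For (b), we have $E'=(E\pm N)^{-1}$.

The element $\tau^N$ need not lie in $\Gamma$, so we take
\[ h=\tau^{-N}\psi\tau^N, \]
which belongs to $\Gamma$ by normality and fixes $\cO$ pointwise. By Lemma~\ref{lem:psi} and the inverse function theorem, there are $\delta_1,r_1>0$ such that the image under $\psi$ of any $\delta_1$-sheet at a point of $\cO$ contains an $r_1$-transversal. We can also arrange that $D\psi$ sends each subspace $\{x=E'y\}$ with $\|E'\|\leq\delta_1$ to a subspace $\{y=Ex\}$ with $\|E\|\leq1/r_1$. Now apply the first part of the proof to $\tau^N$ with constants $(r,\delta_1)$, and to $\tau^{-N}$ with constants $(r_1,\delta)$.
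\end{proof}

\section{Long words and Lagrangian disks}\label{sec:words}

Fix a finite set $S\subset\Gamma$ and a constant $\alpha>0$. Choose $M>0$ so that the derivatives of the elements of $S^{\pm1}$ have norm at most $e^M$ at each point of $\cO$, and let
\[ \beta=\frac{\alpha}{M+6\alpha}. \]
Given a word $\phi_1,\dots,\phi_n$ in $S$, we write $f_{s,t}=\phi_t\cdots\phi_{s+1}$ and $f_t=f_{0,t}$. We set
\[ \rho_t=f_t(\rho_-)\in\cO,\qquad L_t=Df_t(T_{\rho_-}\cL_-),\qquad \kappa(s,t)=\big\|(Df_{s,t}|_{L_s})^{-1}\big\|. \]
Thus $\kappa(s,t)$ is small when $f_{s,t}$ stretches every vector in the split Lagrangian $L_s$.

\begin{definition}\label{def:entrance}
An interval $[s,t]$ with integer endpoints is \emph{slow} if $\kappa(s,t)>e^{-6\alpha(t-s)}$. Let $C\geq1$.
\begin{itemize}
\item A time $j$ is a \emph{$C$-entrance} if $\angle(L_j,T_{\rho_j}F)\geq1/C$, and every slow $[s,t]\subset[0,j]$ satisfies $t-s\leq C+\beta(j-t)$.
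\item A time $i$ is a \emph{$C$-exit} if every slow $[s,t]\subset[i,n]$ satisfies $t-s\leq C+\beta(s-i)$.
\item A time $i$ is a \emph{reverse $C$-entrance} if $n-i$ is a $C$-entrance for the word $\phi_n^{-1},\dots,\phi_1^{-1}$, with $(\rho_+,\cL_+)$ in place of $(\rho_-,\cL_-)$.
\end{itemize}
\end{definition}

The goal of this section is the following.

\begin{proposition}\label{prop:deterministic}
For every $C\geq 1$ there is an $h\in\Gamma$ with the following property. Suppose we are given a word of length $n$ and times
\[ 0<j_1<i_1<j_2<i_2<\dots<j_k<i_k<n \]
such that for each $a$ we have $f_{j_a,i_a}=h$, the time $j_a$ is a $C$-entrance, and the time $i_a$ is both a $C$-exit and a reverse $C$-entrance. Then $f_n(\cL_-)$ meets $\cL_+$ transversely in at least $2^k$ points.
\end{proposition}

At each $\rho\in\cO$ we fix a smooth chart, centered at $\rho$, with values in $T_\rho X$ and with derivative the identity. We choose the charts at $\rho_\pm$ so that they take $\cL_\pm$ into its tangent space. (The points $\rho_-$ and $\rho_+$ are distinct, since $\pi_1(S^3)$ is trivial.) Given a Lagrangian subspace $L\subset T_\rho X$, we say that a disk is \emph{$(R,\sigma)$-flat along $L$} if in this chart it is the graph of a $C^1$ map
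\[ \xi\colon\{u\in L\mid |u|\leq R\}\to L^\perp\qquad\text{with}\qquad |\xi|\leq\sigma R,\quad\|D\xi\|\leq\sigma. \]
For example, $\cL_-$ contains an $(R,0)$-flat disk along $L_0$ for all small $R$.

\begin{lemma}\label{lem:perron}
For every $C$ there is a $K\geq1$, independent of the word, with the following property. Let $j$ be a $C$-entrance, let $i<j$, and let $D$ be an $(R,\sigma)$-flat disk along $L_i$ with $R,\sigma\leq1/(2K)$. Assume either that
\begin{enumerate}[label=(\alph*)]
\item $i$ is a $C$-exit, or that
\item $\sigma=0$.
\end{enumerate}
Then $f_{i,j}(D)$ contains an $(R/K,\,K^2(\sigma+R))$-flat disk along $L_j$.
\end{lemma}

\begin{proof}
For $i\leq t\leq j$, let $\ell(t)=\min(t-i,j-t)$ in case (a), and let $\ell(t)=j-t$ in case (b). In this proof, $A\lesssim B$ means that $A$ is at most $B$ times a constant which depends only on $C$, $S$, $\alpha$, and the charts.

A slow interval $[s,t]\subset[i,j]$ has length at most $C+\beta\min(\ell(s),\ell(t))$, and we always have $\kappa(s,t)\leq e^{M(t-s)}$. By the definition of $\beta$, it follows that
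\begin{equation}\label{eq:tempered}
\kappa(s,t)\lesssim e^{\alpha\min(\ell(s),\ell(t))}\,e^{-6\alpha(t-s)}\qquad\text{for all }i\leq s\leq t\leq j.
\end{equation}
Set $\kappa(t,s)=\kappa(s,t)$. Since $\ell$ is 1-Lipschitz, summing a geometric series gives
\begin{equation}\label{eq:kernel}
\sum_{s=i}^j\kappa(s,t)\,e^{-p\alpha\ell(s)}\lesssim e^{-(p-1)\alpha\ell(t)}\qquad\text{for }0\leq p\leq4.
\end{equation}
For a sequence $z=(z_t)$, we write $\|z\|_p=\max_t e^{p\alpha\ell(t)}|z_t|$.

In the charts at $\rho_{t-1}$ and $\rho_t$, the map $\phi_t$ has the form $z\mapsto A_tz+E_t(z)$. Since $S$ and $\cO$ are finite, we have $|E_t(z)|\lesssim|z|^2$ and $\|DE_t(z)\|\lesssim|z|$ on a ball of uniform radius. With respect to the decompositions $L_t\oplus L_t^\perp$, we have
\[ A_t=\begin{pmatrix}a_t&b_t\\0&c_t\end{pmatrix},\qquad \|b_t\|\leq e^M. \]
Write $a_{s,t}=a_t\cdots a_{s+1}$ and $c_{s,t}=c_t\cdots c_{s+1}$. The symplectic form identifies $L_t^\perp$ isometrically with the dual of $L_t$, and $A_t$ is symplectic, so
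\[ \|c_{s,t}\|=\|a_{s,t}^{-1}\|=\kappa(s,t). \]

We first solve the linear problem $z_t=A_tz_{t-1}+q_t$ for $z_t=(u_t,v_t)$, with boundary conditions $v_i=v$ and $u_j=u$. In case (b) we only allow $v=0$. Writing $q_t=(q_t',q_t'')$, the unique solution is
\begin{align*}
v_t&=c_{i,t}v+\sum_{i<s\leq t}c_{s,t}\,q_s'',&
u_t&=a_{t,j}^{-1}u-\sum_{t<s\leq j}a_{t,s}^{-1}\big(b_sv_{s-1}+q_s'\big).
\end{align*}
We have $\ell(j)=0$, and in case (a) also $\ell(i)=0$. So \eqref{eq:kernel}, applied first with $p=4$ and then with $p=3$, gives
\begin{equation}\label{eq:linear}
\|(v_t)\|_3\lesssim|v|+\|q\|_4,\qquad \|z\|_2\lesssim|u|+|v|+\|q\|_4.
\end{equation}

Now let $D$ be the graph of $\xi$. Given a sequence $z$ with $\|z\|_2\leq R$, let $\Phi_u(z)$ be the solution of the linear problem with
\[ v=\xi(u_i),\qquad q_t=E_t(z_{t-1}). \]
A fixed point of $\Phi_u$ is an orbit which starts on $D$ and ends at a point whose $L_j$-coordinate is $u$. We have $\|q\|_4\lesssim R^2$, and $z\mapsto q$ has Lipschitz constant $\lesssim R$ from $\|\cdot\|_2$ to $\|\cdot\|_4$. By \eqref{eq:linear} there is therefore a uniform constant $K$ such that, for $R\leq1/K$,
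\begin{align*}
\|\Phi_u(z)\|_2&\leq\tfrac K2\big(|u|+(\sigma+R)R\big),\\
\|\Phi_u(z)-\Phi_{\tilde u}(\tilde z)\|_2&\leq\tfrac K2\big(|u-\tilde u|+(\sigma+R)\|z-\tilde z\|_2\big).
\end{align*}
The $L_j^\perp$-coordinate of the last term of $\Phi_u(z)$ does not depend on $u$, so it obeys the same two bounds with the terms involving $u$ and $\tilde u$ removed.

If $R,\sigma\leq1/(2K)$ and $|u|\leq R/K$, then $\Phi_u$ is a $\frac12$-contraction of the ball $\|z\|_2\leq R$. Its fixed point is $K$-Lipschitz in $u$, and it is $C^1$ in $u$ by the implicit function theorem. If we write its last term as $(u,\eta(u))$, then
\[ |\eta|\leq K(\sigma+R)R,\qquad \|D\eta\|\leq K^2(\sigma+R). \]
The graph of $\eta$ is the desired disk.
\end{proof}

We also need to pass between flat disks and the disks of Section~\ref{sec:twists}.

\begin{lemma}\label{lem:compare}
Let $\rho\in\cO$, and let $L\subset T_\rho X$ be Lagrangian. The constants below can be chosen independently of $\rho$ and $L$.
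\begin{enumerate}[label=(\alph*)]
\item For every $C$ there is a $\sigma_0>0$, and for every $R\leq\sigma_0$ there is an $r>0$, such that the following holds. If $\angle(L,T_\rho F)\geq1/C$, then $L$ has the form $\{y=Ex\}$ with $\|E\|\leq1/r$, and every $(R,\sigma_0)$-flat disk along $L$ contains an $r$-transversal on which $|y-y_\rho|\leq r_0$.
\item There is a $K'$ such that the following holds for all small $R$. If $\delta\leq R^2$, and $L$ has the form $\{x=E'y\}$ with $\|E'\|\leq\delta$, then every $\delta$-sheet at $\rho$ contains an $(R,K'R)$-flat disk along $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the linear map $dx|_L$ is invertible, and its inverse is bounded in terms of $C$. Parametrize the flat disk by $u\in L$. Then the function $x$ on this disk has size $O(\sigma_0R)$ at $u=0$, and its derivative is within $O(\sigma_0+R)$ of $dx|_L$. If $\sigma_0$ is small, then $x$ is injective on the disk, its inverse has bounded derivative, and its image contains a ball about $0$ of radius comparable to $R$. This gives the transversal.

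In (b), the torus $F$ appears in the chart at $\rho$ as the graph over $T_\rho F$ of a function which vanishes to second order at $0$. The sheet is $O(\delta)$-close to $F$ in the $C^1$ sense, and $L$ is $O(\delta)$-close to $T_\rho F$. So over the ball of radius $R$ in $L$, the sheet is a graph of height $O(R^2+\delta)$ and slope $O(R+\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deterministic}]
Given $C$, take $K$ from Lemma~\ref{lem:perron}, large enough to work for reversed words as well, and take $\sigma_0$ and $K'$ from Lemma~\ref{lem:compare}. Choose $R$ small enough that $\cL_\pm$ contains an $(R,0)$-flat disk at $\rho_\pm$, that Lemma~\ref{lem:compare}(b) applies, and that
\[ \max(R,K'R)\leq\frac1{2K},\qquad K^2(K'+1)R\leq\sigma_0. \]
Let $r$ be the constant which Lemma~\ref{lem:compare}(a) provides for the radius $R/K$. Set $\delta=\min(R^2,r/2)$, and let $h$ be given by Proposition~\ref{prop:duplicate} for these values of $r$ and $\delta$.

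We claim that $f_{j_a}(\cL_-)$ contains $2^{a-1}$ disjoint disks which are $(R/K,\sigma_0)$-flat along $L_{j_a}$. For $a=1$ this is Lemma~\ref{lem:perron}(b).

Suppose the claim holds for some $a<k$. Each of the disks contains an $r$-transversal by Lemma~\ref{lem:compare}(a). Proposition~\ref{prop:duplicate} then shows that $f_{i_a}(\cL_-)$ contains $2^a$ disjoint $\delta$-sheets at $\rho_{i_a}$, and that $L_{i_a}$ has the form $\{x=E'y\}$ with $\|E'\|\leq\delta$. By Lemma~\ref{lem:compare}(b), each sheet contains an $(R,K'R)$-flat disk along $L_{i_a}$. Applying Lemma~\ref{lem:perron}(a) on the interval $[i_a,j_{a+1}]$ proves the claim for $a+1$.

At the last step we aim at a different point of $\cO$, namely $\rho'=f_{i_k,n}^{-1}(\rho_+)$. The claim and Proposition~\ref{prop:duplicate}(a) show that $f_{i_k}(\cL_-)$ contains $2^k$ disjoint $\delta$-sheets at $\rho'$. On the other hand, $i_k$ is a reverse $C$-entrance. So Lemmas~\ref{lem:perron}(b) and \ref{lem:compare}(a), applied to the reversed word, show that $f_{i_k,n}^{-1}(\cL_+)$ contains an $r$-transversal $\{y=\zeta(x)\}$ with $|\zeta-y_{\rho'}|\leq r_0$.

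If $\{x=\xi(y)\}$ is one of the sheets, then $\xi\circ\zeta$ maps the ball $|x|\leq r$ to itself, and its derivative has norm at most $\delta/r\leq\frac12$. Its fixed point is a transverse intersection of the sheet with the transversal. Thus $f_{i_k}(\cL_-)$ meets $f_{i_k,n}^{-1}(\cL_+)$ transversely in at least $2^k$ points, and we finish by applying $f_{i_k,n}$.
\end{proof}

\section{Random words}\label{sec:random}

Let $(f_n)$ be a random walk on $\Gamma$, and let $S$ be the support of its steps. The inverses of the steps also define a random walk on $\Gamma$. We choose all constants below so that they work for both walks.

We need some standard results on random matrices. Let $V$ be a symplectic vector space of dimension $2m$. Let $A_t$ be a product of $t$ independent random elements of $\Sp(V)$, with a common finitely supported distribution whose support generates a Zariski dense semigroup. Let $W\subset\bigwedge^mV$ be the primitive part, which is spanned by the Pl\"ucker vectors of Lagrangian subspaces.

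Gol'dsheid and Margulis \cite{gm} proved that the Lyapunov exponents of $A_t$ are distinct, so that $\lambda_1>\dots>\lambda_m>0$, and that the action on $W$ is proximal. This action is also strongly irreducible, with top exponent $\lambda_1+\dots+\lambda_m$. The theorems of Furstenberg, Guivarc'h--Raugi, and Le Page then give the following; see \cite[Chapters III--V]{bl} or \cite{bq}.
\begin{enumerate}[label=(\roman*)]
\item For each $\epsilon>0$, the probability that
\[ \big\|{\textstyle\bigwedge^m}A_t\,\omega\big\|<e^{(\lambda_1+\dots+\lambda_m-\epsilon)t}\qquad\text{or}\qquad\big\|{\textstyle\bigwedge^{m-1}}A_t\big\|>e^{(\lambda_1+\dots+\lambda_{m-1}+\epsilon)t} \]
decays exponentially in $t$, uniformly over unit vectors $\omega\in W$.
\item The projective space of $W$ has a unique stationary probability measure, and it gives zero mass to every hyperplane. The distribution of $[\bigwedge^mA_t\,\omega]$ converges weakly to this measure, uniformly in $\omega$.
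\end{enumerate}

\begin{lemma}\label{lem:random}
There are positive constants $\alpha,c_0,C_0,\vartheta,w_0$, with $C_0\geq1$, such that for every $\rho\in\cO$ and every split Lagrangian $L\subset T_\rho X$ we have
\begin{align}
\Prob\Big(\big\|(Df_t|_L)^{-1}\big\|>e^{-6\alpha t}\Big)&\leq C_0e^{-c_0t}&&\text{for all }t\geq 0,\label{eq:slow}\\
\Prob\Big(\angle\big(Df_t(L),T_{f_t(\rho)}F\big)<\vartheta\Big)&\leq\tfrac1{20}&&\text{for all }t\geq w_0.\label{eq:angle}
\end{align}
\end{lemma}

\begin{proof}
Both $L$ and the tangent spaces to $F$ along $\cO$ are split, so it suffices to prove such bounds in each summand $V=V_\chi$ of \eqref{eq:split}, with $\frac1{60}$ in place of $\frac1{20}$. Choose a lift to $\Sp(V)$ of $\Prym_\chi(\phi)$ for each $\phi\in S$. Then $Df_t$ acts on $V$ as $\pm A_t$, and Lemma~\ref{lem:dense} says that (i) and (ii) apply. The sign affects neither norms nor subspaces.

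Let $\omega$ be a unit Pl\"ucker vector of the Lagrangian $L\cap V$. The product of the singular values of $A_t|_{L\cap V}$ is $\|\bigwedge^mA_t\,\omega\|$, and the product of the largest $m-1$ of them is at most $\|\bigwedge^{m-1}A_t\|$. So by (i), the smallest one is at least $e^{(\lambda_m-2\epsilon)t}$ outside an event of exponentially small probability. This proves \eqref{eq:slow} for any $\alpha<\lambda_m/6$.

The Lagrangians which fail to be transverse to a given one lie in a hyperplane of $W$. By (ii), a small closed neighborhood of the finitely many hyperplanes coming from the spaces $T_{\rho'}F\cap V$, $\rho'\in\cO$, has stationary measure less than $\frac1{100}$. The uniform convergence in (ii) now proves \eqref{eq:angle}.
\end{proof}

We use this value of $\alpha$ in Definition~\ref{def:entrance}. The steps are independent, so \eqref{eq:slow} says that
\begin{equation}\label{eq:conditional}
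\Prob\big([s,t]\text{ is slow}\ \big|\ \phi_1,\dots,\phi_s\big)\leq C_0e^{-c_0(t-s)}.
\end{equation}

\begin{lemma}\label{lem:sparse}
For every $\eta>0$ there is a $w_1$ with the following property. Outside an event whose probability decays exponentially in $n$, every collection of disjoint slow intervals in $[0,n]$, each of length at least $w_1$, has total length less than $\eta n$.
\end{lemma}

\begin{proof}
Fix a collection of disjoint intervals of length at least $w_1$, with total length at least $\eta n$. It has at most $n/w_1$ members. Applying \eqref{eq:conditional} to each of them in turn shows that they are all slow with probability at most $C_0^{n/w_1}e^{-c_0\eta n}$.

Such a collection is determined by its set of endpoints, which has at most $2n/w_1$ elements. If $w_1$ is large enough, then for all large $n$ the number of such sets times $C_0^{n/w_1}$ is at most $e^{c_0\eta n/2}$. The lemma follows from the union bound.
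\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose $C\geq\max(1,1/\vartheta)$ so large that
\begin{equation}\label{eq:choose-C}
\sum_{a\geq0}\ \sum_{l>C+\beta a}C_0e^{-c_0l}\leq\frac1{20}.
\end{equation}
Let $h\in\Gamma$ be given by Proposition~\ref{prop:deterministic} for this $C$. Since $S$ generates $\Gamma$ as a semigroup, there is an $l_0\geq1$ such that $q=\Prob(f_{l_0}=h)$ is positive. Apply Lemma~\ref{lem:sparse} with $\eta=\beta q/900$ to get $w_1$, and fix an integer
\[ w\geq\max(w_0,\,l_0,\,2w_1/\beta). \]

Divide an initial segment of $[0,n]$ into $b=\lfloor n/(2w+l_0)\rfloor$ consecutive \emph{blocks} of length $2w+l_0$. We write a block as $[j-w,i+w]$, where $i=j+l_0$. We say that it is \emph{marked} if $f_{j,i}=h$. We say that it is \emph{good} if it is marked, $j$ is a $C$-entrance, and $i$ is both a $C$-exit and a reverse $C$-entrance. Below, ``with high probability'' means outside an event whose probability decays exponentially in $n$. We will show that with high probability at least $qb/10$ blocks are good.

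The blocks are marked independently, each with probability $q$. So with high probability at least $\frac9{10}qb$ of them are marked. A marked block can fail to be good for reasons either inside or outside of the block, and we count these separately.

\medskip
\noindent\emph{Failures inside a block.} Consider the following three events.
\begin{enumerate}[label=(\arabic*)]
\item The entrance condition at $j$ fails, either because of the angle or because of a slow interval contained in $[j-w,j]$.
\item The exit condition at $i$ fails because of a slow interval contained in $[i,i+w]$.
\item The analogue of (1) holds for the reverse entrance condition at $i$.
\end{enumerate}
Given the steps up to time $j-w$, event (1) has probability at most $\frac1{10}$, by \eqref{eq:angle}, \eqref{eq:conditional}, and \eqref{eq:choose-C}. It is determined by the steps up to time $j$, so it is independent of whether the block is marked. Given the steps up to time $i$, event (2) has probability at most $\frac1{20}$.

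Thus for each of (1) and (2), the conditional probability given all earlier blocks that a block is marked and this event occurs is at most $q/10$. The same holds for (3) if we condition on all later blocks instead. In each case the number of such blocks is stochastically dominated by a binomial random variable with mean $qb/10$. So with high probability each of the three events occurs in at most $qb/5$ marked blocks.

\medskip
\noindent\emph{Failures outside a block.} Suppose that a slow interval $J$ violates the entrance condition at $j$ and is not contained in $[j-w,j]$, or that it violates the exit condition at $i$ and is not contained in $[i,i+w]$. Then its distance from $j$ or $i$, respectively, is less than $|J|/\beta$. It follows that $|J|+|J|/\beta>w$, and so
\[ |J|>\beta w/2\geq w_1. \]
The block has length at most $3w\leq6|J|/\beta$. It is therefore contained in the $(7|J|/\beta)$-neighborhood $J^*$ of $J$, and $|J^*|\leq15|J|/\beta$.

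By the Vitali covering lemma, we can choose some of these intervals $J$ so that the $J^*$ are disjoint and the blocks which fail in this way have total length at most $3\sum|J^*|$. The chosen intervals $J$ are disjoint and slow, so Lemma~\ref{lem:sparse} says that with high probability
\[ 3\sum|J^*|\leq\frac{45}{\beta}\sum|J|<\frac{qn}{20}. \]
For large $n$ we have $b(2w+l_0)\geq n/2$, so at most $qb/10$ blocks fail in this way. The same bound holds for the reverse entrance condition.

\medskip
Adding up, with high probability the number of good blocks is at least
\[ \Big(\frac9{10}-3\cdot\frac15-2\cdot\frac1{10}\Big)qb=\frac{qb}{10}. \]
Proposition~\ref{prop:deterministic} and Lemma~\ref{lem:count} then give
\[ \cN(Y_{f_n})\geq2^{qb/10}-3\cdot120^g. \]
Since $q$ is fixed and $b$ grows linearly in $n$, this proves \eqref{eq:main}.
\end{proof}

Theorem~\ref{thm:torelli} is the case $\Gamma=\cI$, together with the Borel--Cantelli lemma. Corollary~\ref{cor:casson} is the case $\Gamma=\gamma_k\cI$, together with the results of Morita and of Church, Ershov, and Putman quoted in the introduction.

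\begin{proof}[Proof of Corollary~\ref{cor:knots}]
The genus-2 splitting of $S^3$ is the branched double cover of a 3-bridge splitting of the unknot. By \cite{bh}, the quotient of $\Mod$ by the hyperelliptic involution is the mapping class group of the six-punctured sphere, and the preimage of the pure subgroup is $\Mod[2]$. Choosing each of the two lifts of each step with equal probability gives a random walk $(f_n)$ on $\Mod[2]$, and $Y_{f_n}$ is the branched double cover of $K_n$.

The knot $K_n$ has bridge index at most $3$. If it is $\SU(2)$-simple, then its branched double cover is $\SU(2)$-abelian \cite[Theorem~1.6]{sz}, and so $\cN(Y_{f_n})=0$. Theorem~\ref{thm:general} says that this has exponentially small probability.
\end{proof}

\end{document}
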